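# The Ernst–Brito conjecture for isotropic inelastic hard spheres, for every coefficient of restitution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially homogeneous Boltzmann equation for inelastic hard spheres in $\mathbb R^3$. For every restitution coefficient $e\in[0,1)$ we prove that there is exactly one isotropic self-similar cooling profile. After rescaling, it attracts every nontrivial isotropic solution of finite energy, at an explicit algebraic rate. Such results were known only for $e$ close to $1$. The proof is non-perturbative: the nonlinear flow contracts a Wasserstein distance strictly faster than the gas cools.

## 1. Introduction

Fix $e\in[0,1)$ and put
$$\alpha=\tfrac{1-e}2,\qquad \beta=\tfrac{1+e}2,\qquad z=\alpha\beta\in(0,\tfrac14].$$
Two particles with relative velocity $U=v-v_*$ leave a collision with velocities
$$v',\,v_*'=\tfrac12(v+v_*)\pm\tfrac12(\alpha U+\beta|U|\omega),\qquad\omega\in\mathbb S^2 .$$
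With $d\omega$ the uniform probability measure, the equation $\partial_tf=Q(f,f)$ reads
$$\frac d{dt}\int\varphi\,df_t=\frac12\iiint|U|\,\big[\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big]\,d\omega\,df_t(v)\,df_t(v_*).\tag{1}$$

Write $M_N(f)=\int|v|^Ndf$, and let $D_af$ be the image of $f$ under $v\mapsto av$. Let $\mathcal P$ be the set of isotropic (rotation invariant) probability measures with $M_2<\infty$.

A *solution* is a weakly continuous curve in $\mathcal P$ satisfying (1) for bounded continuous $\varphi$, with $M_2$ locally bounded and $M_3$ locally integrable on $[0,\infty)$.

An *isotropic profile* is a measure $G\in\mathcal P\setminus\{\delta_0\}$ with $M_3(G)<\infty$ and $Q(G,G)=\operatorname{div}(vG)$. Equivalently, $D_{1/(1+t)}G$ is a solution, called the homogeneous cooling state. The conditions on $M_3$ say that the energy dissipation is finite.

### Previous results

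The Ernst–Brito conjecture [EB] predicts that the profile is unique and describes the long-time behaviour of all solutions.

- For Maxwell models, where $|U|$ is replaced by a constant, it was proved in [BC, BCT]. See [BoC] for a Wasserstein approach.
- For hard spheres, Mischler and Mouhot [MM1] proved existence of profiles and Haff's law $M_2(f_t)\asymp t^{-2}$ for all $e\in(0,1)$.
- In [MM2] they proved uniqueness and convergence, without isotropy, for $e$ close to $1$. For convergence, the required closeness depends on the initial datum. They left open whether bifurcations occur at other values of $e$, and whether a continuous branch of profiles exists.
- Alonso, Bagland, Cañizo, Lods and Throm [A1, A2] obtained the first uniqueness result at strong inelasticity beyond Maxwell models. It concerns a one-dimensional model with kernel $|U|^\gamma$ and $\gamma$ small.

To my knowledge, neither uniqueness nor convergence was known for hard spheres outside the weakly inelastic regime, even for isotropic solutions.

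### New results

Let $p=2-2z$, and let $W(f,g)$ be the Wasserstein-1 distance between the laws of $|v|^p$:
$$W(f,g)=\frac p2\int_0^\infty\big|f(|v|^2>w)-g(|v|^2>w)\big|\,w^{-z}\,dw .$$

**Theorem 1.** *Let $e\in[0,1)$.*

1. *There is exactly one isotropic profile $G_e$. It has a density and moments of all orders, and $e\mapsto G_e$ is weakly continuous.*
2. *Every $f_0\in\mathcal P\setminus\{\delta_0\}$ generates a unique solution. As $t\to\infty$,*
$$W(D_tf_t,G_e)=O(t^{-1/130}),\qquad \int(1+|v|^N)\,d|D_tf_t-G_e|\to0\quad\text{for all }N\ge0 .$$
3. *In particular, Haff's law holds with a universal constant: $t^2M_2(f_t)\to M_2(G_e)$.*

Isotropy is used throughout. For anisotropic data the conjecture remains open outside the range of [MM2]. The exponent $1/130$ has not been optimised.

Theorem 1 follows from a monotonicity formula. Define
$$(q,C)=\begin{cases}\big(1,\ 0.286+\tfrac1{10}\min(e,\tfrac1{10})\big)&\text{if }e\le\frac15,\\[2pt]\big(2-4z,\ z(\tfrac{16}{15}+\tfrac45z)\big)&\text{if }e>\frac15,\end{cases}\qquad \ell(f)=M_q(f)^{1/q},\qquad\lambda=\tfrac1{130}.$$
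Note that $1\le q<2$ and $C\le1.3z$.

**Theorem 2.** *For any two solutions, $W(f_t,g_t)$ is nonincreasing. If $f_0,g_0\neq\delta_0$, then*
$$\frac{W(f_t,g_t)}{\big(\ell(f_t)\,\ell(g_t)\big)^{(p+\lambda)/2}}$$
*is also nonincreasing.*

Under dilations the numerator has degree $p$ and the denominator has degree $p+\lambda$. So as the gas cools, the shapes of any two solutions must merge.

The mechanism is that the difference of two tail distribution functions solves a linear equation whose kernel is explicit and almost nonnegative. Weighted $L^1$ distances between tail functions were used for coagulation equations by Fournier and Laurençot [FL]. The reduction of the isotropic elastic equation to energy variables goes back to Carleman.

All decimals below are exact rational numbers. We write $x_\pm=\max(\pm x,0)$.

## 2. Reduction to two inequalities

Let $r=|v|$, $\rho=|v_*|$, $\varepsilon=r^2$ and $\eta=\rho^2$. A dot denotes $\partial_\varepsilon$. Test functions are now functions of $w=|v|^2$, and we always write $X=\sqrt w$.

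Let $\psi_\varphi(r,\rho)$ be the average of the integrand of (1) over $\omega$ and over the directions of $v$ and $v_*$. Write $\psi_N$ when $\varphi=|v|^N$. Let $\nu$ and $\nu_3$ be the averages of $|U|$ and $|U|^3$. They are symmetric in $(r,\rho)$, and
$$\nu=\rho+\frac{r^2}{3\rho},\qquad\nu_3=\rho^3+2\rho r^2+\frac{r^4}{5\rho}\qquad(r\le\rho).$$

Put $A=\frac{1+\alpha}2$, $B=\frac\beta2$ and $k=A/B\in(1,3]$. The velocity $v'$ is uniform on a sphere of radius $R=B|U|$ whose centre has norm $c=|Av+Bv_*|$. We have
$$c^2+kR^2=A\varepsilon+B\eta,\qquad c^2+R^2=A\varepsilon+B\eta-\tfrac z2|U|^2 .\tag2$$
The same holds for $v_*'$ with the particles exchanged. In particular $\psi_2=-z\nu_3$.

**Lemma 3.** *For $r,\rho>0$, the average of $|U|\varphi(|v'|^2)$ equals $\int\varphi(w)\pi(w;r,\rho)\,dw$, where $\pi=j/(\beta^2r\rho)$. Here $j=0$ unless $Y=\sqrt{\rho^2+k(r^2-X^2)}$ is real. Otherwise, with $X_1=|\alpha r-\beta\rho|$ and $X_2=\alpha r+\beta\rho$,*
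$$j=\begin{cases}\min(X,r)\,\mathbf 1_{\beta\rho>\alpha r}&X<X_1\quad\text{(low zone)},\\ \frac12\big[(\rho+Y)/k-|X-r|\big]&X_1<X<X_2\quad\text{(middle zone)},\\ k^{-1}\min(\rho,Y)\,\mathbf 1_{(1+\alpha)r>\alpha\rho}&X>X_2\quad\text{(high zone)}.\end{cases}$$

*Proof.* Given $v$ and $v_*$, the variable $|v'|^2$ is uniform on $[(c-R)^2,(c+R)^2]$. Its density times $|U|$ is $1/(4Bc)$. Also, $c$ has density $c/(2ABr\rho)$ on $I=[|Ar-B\rho|,Ar+B\rho]$.

By (2), the condition $|c-R|\le X\le c+R$ means that $c\in I'=[|AX-BY|,AX+BY]$. Hence $j=|I\cap I'|/(2A)$.

As functions of $X$, $AX+BY$ is concave and $AX-BY$ is increasing. An endpoint of $I'$ meets an endpoint of $I$ only at $X=r,\ X_1,\ X_2$, where respectively
$$Y=\rho,\qquad Y=(1+\alpha)r+\alpha\rho,\qquad Y=|(1+\alpha)r-\alpha\rho|.$$
Comparing the endpoints between these values gives the formula. ∎

Define compactly supported functions $K_1,K_2$ of $w$, vanishing at $0$, by
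$$dK_1=-\partial_\varepsilon[\pi(w;r,\rho)]\,dw+\dot\nu\,\delta_\varepsilon,\qquad dK_2=-\partial_\varepsilon[\pi(w;\rho,r)]\,dw+\dot\nu\,\delta_\eta .$$
Both measures have total mass zero, because $\int\pi\,dw=\nu$. With $K=K_1+K_2$, integration by parts gives
$$\dot\psi_\varphi=\int K\varphi'\,dw-\nu\varphi'(\varepsilon),\qquad\text{and in particular}\qquad\int K\,dw=\nu-z\dot\nu_3 .\tag3$$

The first inequality below gives the contraction. The second limits the speed of cooling.

**Proposition A.** *For all $r,\rho>0$,*
$$\int|K|\,(\varepsilon/w)^z\,dw\le\nu-\Big(pC+\frac z{100}\Big)\rho .$$

**Proposition B.** *For all $r,\rho\ge0$,*
$$\psi_q(r,\rho)\ge-qC\,(r^q\rho+\rho^qr).$$

They are proved in Sections 4 and 5.

## 3. Proof of the theorems

**Existence and energy.** Replace $|U|$ by $\min(|U|,n)$ in (1). The resulting solutions are isotropic, have decreasing energy, and are equicontinuous in time. A subsequence converges to a solution of (1). Its third moment is integrable in time, by Fatou's lemma applied to the dissipation and by $\iint|U|^3df\,df\ge M_3$.

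For any solution, dominated convergence allows the test functions $|v|^2$ and $|v|^q$. The first gives $M_2'=-\frac z2\iint|U|^3df\,df\le-\frac z2(2M_2)^{3/2}$. Combining this with Proposition B, we get for $f_0\neq\delta_0$
$$\ell(f_t)\le M_2(f_t)^{1/2}\le\frac{\sqrt2}{zt},\qquad \frac d{dt}\log\ell(f_t)\ge-CM_1(f_t).\tag4$$

**Proof of Theorem 2.** Let $H(t,w)=f_t(|v|^2>w)-g_t(|v|^2>w)$ and $S=\frac12(f+g)$. For $\varphi'\in C_c^\infty(0,\infty)$, the symmetry of $\psi_\varphi$ gives
$$\frac d{dt}\int\varphi'H\,dw=\iint\psi_\varphi\,d(f-g)\,dS=\iint\dot\psi_\varphi\,H(\varepsilon)\,d\varepsilon\,dS(\rho).$$
By (3), therefore,
$$\partial_tH(w)=\int\Big[\int K(w;\sqrt\varepsilon,\rho)H(\varepsilon)\,d\varepsilon-\nu(\sqrt w,\rho)H(w)\Big]dS(\rho).$$
The right side is locally integrable in time with values in $L^1(w^{-z}dw)$. This follows from Proposition A and $p+1\le3$.

An atom of $S$ at $\rho=0$ causes no difficulty. There the outgoing energies are uniform on $[\alpha^2\varepsilon,\varepsilon]$ and $[0,\beta^2\varepsilon]$. So $K$ is a density plus two point masses, which act on $H$ by dilations. The bound of Proposition A persists as $\rho\to0$ by weak lower semicontinuity.

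Multiplying by $\operatorname{sgn}(H)w^{-z}$ and integrating, we obtain
$$\frac d{dt}W(f_t,g_t)\le-\Big(pC+\frac z{100}\Big)\frac{M_1(f_t)+M_1(g_t)}2\,W(f_t,g_t).$$
Since $z/100\ge\lambda C$, this and (4) prove Theorem 2. In particular, solutions are unique. ∎

**Higher moments.** We use the usual Povzner argument. Let $N>2$. The $\omega$-average of $|v'|^N+|v_*'|^N-r^N-\rho^N$ is homogeneous and locally Lipschitz. It is negative when exactly one of the velocities vanishes. It is therefore at most
$$-c_N(r^N+\rho^N)+C_N(r^{N-1}\rho+\rho^{N-1}r)$$
for some positive constants $c_N,C_N$.

For compactly supported data, Gronwall's lemma then bounds all moments locally in time, uniformly in the truncation. Using $|r-\rho|\le|U|\le r+\rho$ and (4), and changing the constants, we get
$$M_N'\le-c_NM_N^{1+1/N}+C_NM_N/t .$$
Integrating this inequality for $M_N^{-1/N}$ gives
$$M_N(D_tf_t)\le C_N'\qquad(t>0).\tag5$$
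The constant is independent of $f_0$ and locally uniform in $e$. Theorem 2 and Fatou's lemma extend (5) to all $f_0\in\mathcal P$.

**Proof of Theorem 1.** Let $f_0,g_0\ne\delta_0$. By Theorem 2 and (4),
$$W(D_tf_t,D_tg_t)\le\frac{(\sqrt2/z)^{p+\lambda}\,W(f_0,g_0)}{(\ell(f_0)\ell(g_0))^{(p+\lambda)/2}}\;t^{-\lambda}.\tag6$$

*Convergence in $W$.* For $a\in[1,2]$, the curve $g_t=D_af_{at}$ is a solution. So $W(D_tf_t,D_{at}f_{at})=O(t^{-\lambda})$, uniformly in $a$. Summing over dyadic times shows that $D_tf_t$ converges at rate $t^{-\lambda}$ to some $G$. By (6), $G$ does not depend on $f_0$. By (5), all moments converge. Since $M_1\le\ell$, (4) gives $\ell'\ge-C\ell^2$. Hence $\ell(G)\ge1/C$, and $G\neq\delta_0$.

*The profile.* The solution starting from $D_Tf_T$ is $s\mapsto D_{1/(1+s)}D_{T(1+s)}f_{T(1+s)}$. Letting $T\to\infty$, we see that the solution starting from $G$ is $D_{1/(1+s)}G$. So $G$ is a profile.

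If $G'$ is any isotropic profile, the convergence just proved applies to $f_t=D_{1/(1+t)}G'$ and gives $G'=G$.

Suppose $e_n\to e<1$. By (5) and $M_2(G_{e_n})\ge C^{-2}$, the family $G_{e_n}$ is tight, and each limit point is a profile for $e$. Uniqueness gives continuity.

*Strong convergence.* Put $g^T_s=D_Tf_{Ts}$. For each $s>0$ it converges to $D_{1/s}G$, together with all moments. Let $\nu_s(r)=\int\nu(r,\rho)\,dg_s^T$. For $0<\delta<1$, Duhamel's formula reads
$$g_1^T=\exp\Big(-\!\int_\delta^1\nu_s\,ds\Big)g_\delta^T+\int_\delta^1\exp\Big(-\!\int_s^1\nu_{s'}ds'\Big)\Big[\iint\pi(\cdot\,;r,\rho)\,dg_s^T\,dg_s^T\Big]ds .$$
The same formula holds for $D_{1/s}G$.

By Lemma 3 and Scheffé's lemma, $(r,\rho)\mapsto\pi(\cdot\,;r,\rho)$ extends to a continuous map $[0,\infty)^2\to L^1(dw)$ of norm $\nu\le r+\rho$. So the second term converges in $L^1$ as $T\to\infty$. Since $\nu\ge\rho$, the first term has mass at most $\delta^{M_1(G)}+o(1)$.

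Letting $\delta\to0$ shows that $G$ has a density and that $D_Tf_T\to G$ in total variation. The weighted statement follows from (5) and the Cauchy–Schwarz inequality. ∎

## 4. Proof of Proposition A

By homogeneity take $\rho=1$. Put
$$b=1-\frac{(1-z)C}z,\qquad J(K)=|K|\Big(1-\frac rX\Big)-\frac{K_-}z .$$
By concavity, $(r/X)^{2z}\le1-2z(1-r/X)$. Together with (3), this gives
$$\nu-\int|K|(\varepsilon/w)^zdw\ge2z\Big[\tfrac12\dot\nu_3+\int J(K)\,dw\Big].$$
So it suffices to prove
$$\Phi:=\tfrac12\dot\nu_3-1+b+\int J(K)\,dw\ \ge\ 0.005 .\tag7$$

If $e\le\frac15$, then $(1-z)/z=3+4e^2/(1-e^2)$, and the definition of $C$ gives
$$b\ge0.142-0.43e.\tag8$$
If $e>\frac15$, then $\alpha<0.4$ and $b=-\frac1{15}+\frac4{15}z+\frac45z^2$. Hence
$$b\ge\frac{4\alpha-1}{15},\qquad b\ge-0.093+0.55z.\tag9$$
The first bound holds because $3\beta^2\ge1$. The second is a quadratic inequality in $z$ with negative discriminant.

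### 4.1 The kernel

Let $\Gamma=4\beta^2r^3$. Away from its upward jump $\dot\nu$, each $K_i$ satisfies $\Gamma\,dK_i/dw=n_i$, where $n_i=2(j-r\partial_rj)$ and $j$ is given by Lemma 3 for the corresponding particle. Put
$$Y^2=1+k(r^2-X^2),\qquad Z^2=r^2+k(1-X^2).$$
Then
$$\begin{array}{l|c|c|c}
&\text{low zone}&\text{middle zone}&\text{high zone}\\\hline
n_1,\ X<r&2X&\frac1k+X+\frac{1/k-X^2}Y&\frac2k\\
n_1,\ X>r&0&\frac1k-X+\frac{1/k-X^2}Y&2\,\frac{1/k-X^2}Y\\
n_2,\ X<1&2X&X-1+\frac{1-X^2}Z&0\\
n_2,\ X>1&2&1-X+\frac{1-X^2}Z&2\,\frac{1-X^2}Z
\end{array}$$
An entry is replaced by $0$ wherever $j=0$. The middle zones of $n_1$ and $n_2$ are respectively
$$O_1=(|\beta-\alpha r|,\ \beta+\alpha r),\qquad O_2=(|\alpha-\beta r|,\ \alpha+\beta r).$$
Each has length $4zr$ in the variable $w$.

Put $\sigma=\alpha(1+r)$ and $a=\sigma/(1+\sigma)$. At the left end of $O_1$ we have $Y=r+\sigma$. At the left end of $O_2$ we have $Z=1+\sigma$. We record four facts.

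**(F1)** The functions
$$\frac{1/k-X^2}Y=\frac Yk-\frac{r^2}Y,\qquad \frac{1-X^2}Z=\frac1k\Big(Z-\frac{r^2}Z\Big)$$
decrease in $X\ge0$. The second is concave on $[-1,1]$.

**(F2)** On $O_1\cap\{X<r\}$ we have $\max(1,X)\le Y\le r+\sigma$. (For $r\ge1$, use $Y\ge(1+\alpha)r-\alpha\ge r$.) On this set
$$n_1=X\Big(1-\frac XY\Big)+\frac{1+1/Y}k,\qquad\frac{1+r}{3r+1}\le\frac{\beta(1+r)}{r+\sigma}\le\frac{1+1/Y}k\le\frac2k .$$

**(F3)** On $O_2\cap\{X<1\}$,
$$-(1-X)\frac{\sigma-X}{1+\sigma}\le n_2\le X-a .$$
Indeed $Z\le1+\sigma$ there, and $Z^2\ge(r^2+k)(1-X^2)\ge(1+\sigma)^2(1-X^2)$.

**(F4)** $K_1\ge0$ everywhere, and $K_2\ge0$ for $X>1$.

To prove (F4), note that $K_1$ is nondecreasing up to and including its jump at $X=r$. For $X>r$, the function $n_1$ vanishes in the low zone and decreases in the middle zone. It is nonpositive in the high zone. Indeed, $j\ne0$ there requires $(1+\alpha)r>\alpha$, and then $X>\beta+\alpha r>1/(1+\alpha)\ge k^{-1/2}$. So $K_1$ first increases and then decreases to $0$.

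Similarly, $n_2\le0$ for $X>\max(1,\beta r-\alpha)$. If $\beta r-\alpha>1$, then $K_2$ is nondecreasing before that point. This proves (F4).

### 4.2 The case $r\ge1$

**Positivity.** We claim that $K\ge0$. By (F4) it is enough to show that $n_1+n_2\ge0$ for $X<1$. This is clear below $O_2$. The set $O_2\cap\{X<1\}$ lies in $O_1$, and there $X>r-\sigma$. So (F2), (F3) and $\sigma\le\frac{1+r}2$ give
$$-n_2\le\frac{(2\sigma-r)_+}{1+\sigma}\le\frac2{3+r}\le\frac{1+r}{3r+1}\le n_1 .$$
Thus $\int J(K)\,dw=\Theta_1+\Theta_2$, where $\Theta_i=\int K_i(1-r/X)\,dw$.

**The term $\Theta_1$.** Drop the region $X>r$ and integrate by parts:
$$-\Theta_1\le\Gamma^{-1}\int_0^\varepsilon n_1\,(r-X)^2\,dw .$$
Here $n_1\le\frac2k+X(1-\frac X{2r})\mathbf 1_{O_1}$. This follows from (F2), from $Y\le2r$, and from $\beta-\alpha r\le1/k$. Moreover $X(1-\frac X{2r})(r-X)^2\le r^3/8$ and $\int_0^\varepsilon(r-X)^2dw=r^4/6$. Hence
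$$\Theta_1\ge-\frac r{12(1-\alpha^2)}-\frac{\alpha r}{8\beta}.\tag{10}$$

**The term $\Theta_2$.** Let $F_N$ be the average of $|U|(|v_*'|^N-1)$. The definition of $K_2$ gives $\Theta_2=\dot F_2-\partial_rF_1$. By (2),
$$F_2=B\nu(\varepsilon-1)-\tfrac z2\nu_3 .$$
Now let $c=|Av_*+Bv|$. The $\omega$-average of $|v_*'|$ is $R+\frac{c^2}{3R}-\frac{(c-R)_+^3}{3cR}$. Therefore
$$F_1=B(\varepsilon+1)+\frac{A^2+B^2\varepsilon}{3B}-\mathcal R-\nu,$$
where
$$\mathcal R=\frac1{6AB^2r}\int(c-R)_+^3\,dc=\frac2{3\beta^2r}\int_0^1X^3\Big(1-\frac XZ\Big)dX .$$
In the last step we substituted $X=c-R$, so that $c=AX+BZ$.

Since $k\le3r^2$,
$$\frac d{dX}\frac{X^5}Z=\frac{4X^4}Z+\frac{(r^2+k)X^4}{Z^3}\le4X^4\Big(\frac1Z+\frac{r^2}{Z^3}\Big).$$
It follows that
$$\partial_r\mathcal R=\frac2{3\beta^2r^2}\Big[\int_0^1X^4\Big(\frac1Z+\frac{r^2}{Z^3}\Big)dX-\frac14\Big]\ge-\frac{r-1}{6\beta^2r^3}.$$

**Conclusion.** Put $x=1/r$. Then $\nu=r+x/3$ and $\dot\nu_3=\frac32r+x-\frac1{10}x^3$. Collecting terms,
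$$\Phi\ge a_0r+b+a_1x-\frac{x^2}3+a_3x^3-\frac{x^2(1-x)}{6\beta^2},$$
with
$$a_0=\frac{3(1-z)}4-\frac{7\beta}{12}-\frac1{12(1-\alpha^2)}-\frac\alpha{8\beta},\qquad a_1=\frac{1-z}2-\frac\beta6,\qquad a_3=\frac\beta{12}-\frac{1-z}{20}.$$

We can write
$$a_0=\tfrac1{12}-\tfrac7{24}\alpha+\alpha^2\Big(\tfrac34-\tfrac1{12(1-\alpha^2)}-\tfrac1{8\beta}\Big).$$
The bracket is always at least $\frac7{18}$, and it is at least $0.44$ when $\alpha\le0.4$. Hence $a_0\ge0.028$. Also $a_1-a_3=0.3-0.3\alpha+0.55\alpha^2\ge0.259$.

Now use $r\ge1+x^2(1-x)$, $x\ge x^2(2-x)$ and $x^2(1-x)\le\frac4{27}$. We obtain
$$\Phi\ge a_0+b+\min(0,h)-\tfrac4{27}m_+,$$
where
$$h=a_1+a_3-\tfrac13=\tfrac1{30}-\tfrac{11}{30}\alpha+\tfrac9{20}\alpha^2\ge-0.042,\qquad m=\frac1{6\beta^2}-0.287 .$$
There are three cases.

- *$e\le\frac15$.* Convexity in $e$ gives $\frac4{27}m\le0.0563-0.15e$. By (8), $\Phi\ge0.0717-0.28e>0.015$.
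- *$e>\frac15$ and $h\ge0$.* Then $\alpha<0.11$ and $m<0$. By (9), $\Phi\ge\frac1{60}-\frac\alpha{40}+0.44\alpha^2>0.016$.
- *$e>\frac15$ and $h<0$.* By (9),
$$a_0+b+h\ge0.0236-0.109\alpha+0.34\alpha^2>0.014 .$$
Since $\beta^{-2}\le1+2\alpha+6.2\alpha^2$ for $\alpha\le0.4$, we also have
$$a_0+b+h-\tfrac4{27}m\ge0.0414-0.159\alpha+0.186\alpha^2>0.007 .$$

This proves (7) for $r\ge1$.

### 4.3 The case $r<1$

Now $\dot\nu=\frac13$, $\ \frac12\dot\nu_3-1=\frac15r^2$ and $a\le\frac12$. Write $n=n_1+n_2$.

**Step 1: the region $X<r$.** We show that
$$\int_{X<r}J(K)\,dw\ge-\frac{r^2}{15\beta^2}-0.008 .\tag{11}$$

First, $n\le4X$. Below $O_1$ this is clear. The set $O_1\cap\{X<r\}$ lies in $O_2$. There $n_1-2X$ decreases from its initial value $\sigma r/(r+\sigma)\le a$, while $n_2\le X-a$. Hence $\Gamma K\le\frac83X^3$.

Next, (F2) and (F3) give:

- $n_1\ge2X$ and $n_2\ge-(a-\frac23X)_+$ for $X\le\frac13$;
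- $n_1\ge\frac12\ge-n_2$ for $X\ge\frac13$.

So $n\ge0$ for $X\ge\frac38a$, and $n\ge\frac83X-a$ for $X\le\frac9{16}a$. Consequently
$$\Gamma K_-\le\big(aX^2-\tfrac{16}9X^3\big)_+,\qquad\Gamma|K|\le\tfrac83X^3+\big(aX^2-\tfrac{40}9X^3\big)_+ .\tag{12}$$
The term $\frac83X^3$ contributes $r^2/(15\beta^2)$ to $\int|K|(r/X-1)\,dw$. This proves (11) if $K\ge0$ on the region.

Since $n\ge0$ below $O_2$, the kernel can be negative only if $|\sigma-r|=|\alpha-\beta r|<\frac38a$. As $\sigma\ge a+a^2$, this forces $r>a(\frac58+a)$. In that case (12) bounds the additional loss by
$$\Big(\frac9{16}\Big)^4\frac{a^5}{40z\beta^2r^3}+\Big(\frac9{40}\Big)^3\frac{a^4}{24\beta^2r^2}\le0.0076+0.0004 .$$
Here we used
$$\big(\tfrac58+a\big)^3\ge\tfrac{27}4\big(\tfrac58\big)^2a,\qquad \frac a{z\beta^2}\le\frac2{(1+2\alpha)\beta^3}\le8,\qquad \frac{a^2}r\le\frac49 .$$
This proves (11).

**Step 2: lower bounds for $K_2$.** Below $O_2$ we have $K_2\ge0$. For $\alpha+\beta r<X<1$, integrating $dK_2$ down from infinity gives
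$$K_2=\frac2{3(1+\alpha)^2}-\frac13\ge-\kappa,\qquad\kappa:=\frac{(1-5e)_+}{27}.$$
On $O_2$ we claim that
$$K_2\ge-P,\qquad P:=\frac{\alpha(1+r)^2}{4(1+\alpha)r}.\tag{13}$$

Put $\xi=\alpha-\beta r$ and $x_0=\alpha+\beta r^2$. At $X=\alpha\mp\beta r$, the concave function $X-1+(1-X^2)/Z$ takes the values $\mp\beta r(1\pm r)/(1+\alpha\pm\alpha r)$. Hence $n_2\ge(X-x_0)/(1+\alpha)$ on $O_2$.

If $|\xi|\ge x_0$, then (13) is immediate. Otherwise
$$\int_{|\xi|}^{x_0}(x_0-X)\,2X\,dX=\tfrac13(x_0-\xi)^2(2\xi+x_0)+\tfrac43\xi_-^3\le\alpha\beta^2r^2(1+r)^2+\tfrac43\xi_-^3 .$$
The low zone contributes $+\frac43\xi_-^3$ to $\Gamma K_2$, so (13) follows.

**Step 3: the region $X>r$.** Put $\tilde K=K+\kappa\mathbf 1_{X<1}$. On this region the slope of $J$ in $K$ is at most $1/z-(1-r/X)$. So
$$\int_{X>r}J(K)\,dw\ge\Sigma-\kappa\Big[\frac{1-r^2}z-(1-r)^2\Big],\qquad\Sigma:=\int_{X>r}J(\tilde K)\,dw .\tag{14}$$

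On $r<X<\beta-\alpha r$, the table gives
$$K_1=c_0:=\tfrac13(1+\beta^{-2})\ge\tfrac23 .$$
Over this interval, $\int(1-r/X)\,dw=L^2$, where $L=(\beta-(1+\alpha)r)_+$. We have the following bounds.

- Off $O_2$, $\tilde K\ge K_1\ge0$.
- On $O_2\cap\{X<\beta-\alpha r\}$, $\tilde K\ge c_0-P$.
- On the rest of $O_2$, $\tilde K\ge\min(0,c_0-P)$.

Only the last needs proof. That set is the interval $(\max(r,\beta-\alpha r),\ \alpha+\beta r)$, which lies in $O_1\cap O_2$. By (F1), $n$ decreases there, so $\tilde K$ is concave in $w$. At the right end $\tilde K\ge0$. If the left end is $\beta-\alpha r>r$, then $\tilde K\ge c_0-P$ there. Otherwise the left end is $r\ge1/k\ge\frac13>\frac9{16}a$, and $\tilde K\ge0$ there by (12).

Since $\alpha\beta^2\le\frac4{27}$ and $(1+\alpha)(1+\beta^2)\ge\frac{15}8$, we have
$$P\le c_0/2\qquad\text{for }r\ge\tfrac16.\tag{15}$$

If $P\le c_0$, then $\tilde K\ge0$, and
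$$\Sigma\ge(c_0-P)L^2,\qquad\Sigma\ge c_0L^2-4zrP.\tag{16}$$
If $P>c_0$, then $r<\frac16$, and
$$\begin{aligned}\Sigma&\ge c_0(L^2-4zr)-4r(P-c_0)\\&\ge\tfrac{1+\beta^2}3+c_0r(2-4\alpha+6\alpha^2)-\tfrac{(1+r)^2}3\ \ge\ \tfrac1{12}.\end{aligned}\tag{17}$$
In all cases $\Sigma\ge0$.

**Step 4: conclusion.** By (11) and (14),
$$\Phi\ge b-0.008+\frac{3\beta^2-1}{15\beta^2}r^2+\Sigma-\kappa\Big[\frac{1-r^2}z-(1-r)^2\Big].$$

Suppose $e\le\frac15$. Then $z\ge\frac6{25}$, and $\frac{1-3\beta^2}{15\beta^2}\le\frac{1-5e}{15}$ by convexity in $e$. Using (8),
$$\Phi\ge b-0.008-\frac{1-5e}{27}\Big(\frac{19}6+2r-\frac{101}{30}r^2\Big)\ge0.134-0.43e-0.129(1-5e)\ge0.005 .$$

Suppose $e>\frac15$. Then $\kappa=0$ and $3\beta^2>1$. By (9) it suffices to show that
$$\frac{3\beta^2-1}{15\beta^2}r^2+\Sigma\ge\frac4{15}(0.3-\alpha).\tag{18}$$
This is clear if $\alpha\ge0.3$, and it follows from (17) if $P>c_0$. So assume $\alpha<0.3$ and $P\le c_0$.

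If $r\le\frac16$, the second bound in (16) gives
$$\Sigma\ge\tfrac23\big(0.7-\tfrac{1.3}6\big)^2-0.21\cdot\tfrac3{13}\cdot\tfrac{49}{36}>0.08 .$$

If $r\ge\frac16$, then $\Sigma\ge c_0L^2/2$ by (15) and (16). Apply the Cauchy–Schwarz inequality to $\beta\le(1+\alpha)r+L$. It shows that the left side of (18) is at least
$$\Big[\frac{15(1+\alpha)^2}{3\beta^2-1}+\frac6{1+\beta^2}\Big]^{-1}\ge\frac{2-6\alpha+3\alpha^2}{21+35\alpha}.$$
This exceeds the right side of (18), because $0.32-3.2\alpha+\frac{37}3\alpha^2>0$. Proposition A is proved. ∎

## 5. Proof of Proposition B

By symmetry, homogeneity and continuity, take $0<r\le\rho=1$. Put
$$E=1+\varepsilon,\qquad u=\frac{2r}E,\qquad y=\frac{1-\varepsilon}E .$$
Then $u^2+y^2=1$ and $1+r=\sqrt{E(1+u)}$. Also $|U|^2=E(1-u\tau)$, where $\tau$ is uniform on $[-1,1]$.

Let $\langle\cdot\rangle$ denote the average over $\tau$ with weight $|U|/\nu$. This weight is concave and decreasing in $\tau$. Moreover
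$$\langle u\tau\rangle=1-\frac{\nu_3}{\nu E}=-\frac{\frac23\varepsilon-\frac2{15}\varepsilon^2}{\nu E},\qquad \frac{\nu^2}E=1-\frac{u^2E(3-\varepsilon)}{36}.$$
These facts give
$$\langle u\tau\rangle\ge-\frac{u^2}5,\qquad\langle\tau^2\rangle\le\frac13,\qquad\langle\tau^3\rangle\ge\langle\tau\rangle,\qquad\nu\le\sqrt E\Big(1-\frac{u^2}{24}\Big).\tag{19}$$

### 5.1 The case $e\le\frac15$

Here $q=1$. The $\omega$-average of $|v'|$ is $\max(c,R)+\min(c,R)^2/(3\max(c,R))$, which is at least $(c^2+\frac23R^2)^{1/2}$.

Put $\zeta=\beta-\frac56\beta^2\le0.3$. By (2),
$$\psi_1\ge\nu\sqrt E\,\big(\gamma-\sqrt{1+u}\big),$$
where
$$\gamma=\sqrt{2(1-\zeta)}\;\frac12\sum_\pm\big\langle\sqrt{1+\xi_\pm}\big\rangle,\qquad\xi_\pm=\frac{\zeta u\tau\pm\alpha y}{1-\zeta}.$$
(Here $\pm$ labels the two particles.) We have $\frac\zeta{1-\zeta}\le\frac37$ and $\frac\alpha{1-\zeta}\le\frac{12}{17}$, so $|\xi_\pm|\le0.826$. On that range,
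$$\sqrt{1+\xi}\ge1+\tfrac12\xi-0.17\xi^2+0.096\xi^3 .$$
To see this, note that $(\sqrt{1+\xi}-1-\xi/2)/\xi^2=-\frac12(1+\sqrt{1+\xi})^{-2}$ is concave, so only the two endpoints need checking.

Averaging with (19) and $u^2y^2\le\frac14$ gives
$$\frac12\sum_\pm\big\langle\sqrt{1+\xi_\pm}\big\rangle\ge1-0.0548u^2-0.0848y^2-0.0031\ge0.912+0.03u^2 .$$
Let $\bar e=\min(e,0.1)$. Then $2(1-\zeta)=\frac{17}{12}-\frac e6+\frac5{12}e^2\ge(1.19-0.07\bar e)^2$. Hence
$$\gamma\ge1.0852+0.0357u^2-0.066\bar e .$$

Now use $\sqrt{1+u}\le1.0435+0.3727u$, $\ u^2\ge1.6u-0.64$ and $1\ge u(2-u)$. We get
$$\sqrt{1+u}-\gamma\le u\,\big[0.3156-(0.0188-0.066\bar e)(2-u)\big].$$
The bracket times $1-u^2/24$ is at most $0.286$ when $\bar e=0$, and at most $0.296$ when $\bar e=0.1$. By linearity in $\bar e$ it is at most $C$. By (19), $\psi_1\ge-CuE=-2Cr$, as required.

### 5.2 The case $e>\frac15$

Put $\theta=2z$ and $s=1-\theta=q/2$.

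**Step 1: the gain term.** The variable $|v'|^2$ is uniform on a subinterval of $[0,2(c^2+R^2)]$ with the same midpoint. By concavity of $w^s$, the $\omega$-average of $|v'|^q$ is at least $(2c^2+2R^2)^s/(1+s)$.

By (2), for the two particles,
$$2c^2+2R^2=E(1-\delta_\pm),\qquad\delta_\pm=z(1-u\tau)\pm\alpha y\le z+\sqrt{z^2+\alpha^2}<\tfrac34 .$$
For $\delta\le\frac34$, Taylor's formula gives
$$(1-\delta)^s=1-s\delta-s\theta\delta^2\int_0^1\frac{(1-x)\,dx}{(1-x\delta)^{1+\theta}}\ge1-s\delta-\tfrac89s\theta\delta^2,$$
because the integral is largest at $\delta=\frac34$, $\theta=\frac12$.

By (19) and $\alpha\le\frac53z$,
$$\tfrac12\sum_\pm\langle\delta_\pm\rangle\le z\big(1+\tfrac15u^2\big),\qquad\tfrac12\sum_\pm\langle\delta_\pm^2\rangle\le z^2\Lambda,\qquad\Lambda=1+\tfrac{11}{15}u^2+\tfrac{25}9y^2 .$$
Therefore the average of $|U|(|v'|^q+|v_*'|^q)$ is at least
$$\nu E^s\Big[1-\frac{\theta u^2}{10}+\theta^2\,\frac{\frac12+\frac1{20}u^2-\frac29\theta(1-\theta)\Lambda}{1-\theta/2}\Big].$$
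The last fraction is at least $0.37+0.17u^2$. By linearity in $u^2$, it suffices to check $u=0$ and $u=1$. These cases follow from
$$0.13-0.655\theta+0.839\theta^2>0,\qquad0.01-0.116\theta+0.385\theta^2>0 .$$
Thus
$$\psi_q\ge\nu\big(E^s\gamma(\theta)-1-r^q\big),\qquad\gamma(\theta)=1-\tfrac1{10}\theta u^2+\theta^2(0.37+0.17u^2).$$

**Step 2: reduction to two values of $\theta$.** Write $qC=\theta(1-\theta)\hat C(\theta)$, where $\hat C(\theta)=\frac{16}{15}+\frac25\theta$. Truncating the binomial series of $r^{1-2\theta}$ about $r=1$ gives
$$r^q\le\Pi:=r^2+\theta r(1-r^2)+2\theta^2r(1-r)^2 .$$
Since $\nu\ge1\ge qC$, it suffices to prove the proposition with $r^q$ replaced by $\Pi$ on both sides. Moreover,
$$(1-\theta)(\Pi+r)-r(1+r-2r\theta)=\theta r(1-r)(1-2\theta)\big(r+\theta(1-r)\big)\ge0 .$$
So it suffices to prove, for all $\theta\in(0,\frac12]$, that
$$\nu\Big[r(1-r^2)+2\theta r(1-r)^2+\frac{E-E^{1-\theta}\gamma(\theta)}\theta\Big]\le\hat C(\theta)\,r\,(1+r-2r\theta).\tag{20}$$

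The right side of (20) is concave in $\theta$. The left side is convex. Indeed, $(1-E^{-\theta})/\theta$, $E^{-\theta}$ and $-\theta E^{-\theta}$ are all convex on this range, because $1\le E\le2$. So only $\theta\to0$ and $\theta=\frac12$ need checking.

**Step 3: the limit $\theta\to0$.** The bound $\log(1+\varepsilon)\le\varepsilon(6+\varepsilon)/(6+4\varepsilon)$ gives
$$E\log E+\tfrac1{10}Eu^2\le\tfrac75\varepsilon+\tfrac15\varepsilon^2\qquad(0\le\varepsilon\le1).$$
So the left side of (20) is at most
$$r\Big(1+\frac{r^2}3\Big)\Big(1+\frac75r-r^2+\frac15r^3\Big)=r\Big[\frac{16}{15}(1+r)-\frac{(1-r)^5}{15}\Big]\le\frac{16}{15}r(1+r).$$

**Step 4: the value $\theta=\frac12$.** Here (20) reads
$$\nu\sqrt E\,\big(\sqrt{1+u}-\gamma\big)\le\tfrac{19}{60}uE,\qquad\gamma=1.0925-0.0075u^2 .$$
From $\sqrt{1+u}\le1.0607+0.3536u$ and $1\ge u(2-u)$ we get $\sqrt{1+u}-\gamma\le u(0.29+0.04u)$.

Finally, $(1-u^2/24)(0.29+0.04u)$ increases on $[0,1]$ to the value $0.31625<\frac{19}{60}$. With (19), this proves (20) and Proposition B. ∎
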